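\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathbf W}
\newcommand{\G}{\mathbf G}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}
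\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Jacquet--Rallis transfer for Schwartz functions of polynomial type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over the real numbers the infinitesimal Jacquet--Rallis transfer exists, in every rank and in both directions, within the class of polynomial multiples of the Gaussian. This was conjectured by Mihatsch, Sankaran, and Yang. We also show that the orbital integrals of such functions form a direct sum of simple modules over the algebra of radial parts, one for each signature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq 1$, and let $\G=\GL_n(\C)$ act on the space $\W$ of triples $x=(A,v,u)$, consisting of a complex $n\times n$ matrix, a column and a row, by $gx=(gAg^{-1},gv,ug^{-1})$. The approach of Jacquet and Rallis \cite{JR} to the unitary Gan--Gross--Prasad conjecture compares orbital integrals on different real forms of this representation. The \emph{linear} form is the space $W_\lin$ of real triples, with the group $G_\lin=\GL_n(\R)$. The \emph{unitary} forms are
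\[
W_p=\{x\in \W: A^*=I_pAI_p,\ u=v^*I_p\},\qquad G_p=\mathrm U(p,n-p),\qquad 0\le p\le n,
\]
where $I_p=\diag(1_p,-1_{n-p})$ and $*$ is the conjugate transpose. The invariants
\[
\pi(x)=(\tr A,\dots,\tr A^n,\ uv,\ uAv,\dots,uA^{n-1}v)
\]
are real on all of these forms. The matrix $H(x)=(uA^{i+j}v)_{0\le i,j<n}$ and its determinant $\Delta$ are polynomials in $\pi(x)$. The set $\B=\{b\in\R^{2n}:\Delta(b)\neq0\}$ is the disjoint union of the chambers $\B_p$ on which $H$ has signature $(p,n-p)$.

Let $(W,G)$ be one of the real forms, with a Haar measure on $G$. In the linear case put $\omega(x)=\sgn\det(v,Av,\dots,A^{n-1}v)$ and $\eta=\sgn\det$, and in the unitary cases put $\omega=1$ and $\eta=1$. The \emph{orbital integral} of a Schwartz function $f\in\cS(W)$ is the function on $\B$ given by
\begin{equation}\label{eq:orb}
\cO f(b)=\int_G f(gx)\,\omega(gx)\,dg,\qquad x\in W,\quad \pi(x)=b.
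\end{equation}
For $W=W_p$ it is defined on $\B_p$, and we extend it by zero. One says that $f\in\cS(W_\lin)$ and a family $f_p\in \cS(W_p)$ are \emph{transfers} of each other if $\cO f=\sum_p\cO f_p$.

In this paper, we study transfer for functions of \emph{polynomial type}. These are the elements of
\[
\cP_\aleph=\C[W_\aleph]\,e^{-|x|^2/2},\qquad |x|^2=\tr(AA^*)+v^*v+uu^*,\qquad \aleph\in\{\lin,0,\dots,n\}.
\]
On each real form $|x|^2$ is a majorant of the invariant form $\tr A^2+2uv$, and $\cP_\aleph$ is the Harish-Chandra module of the Weil representation on $\cS(W_\aleph)$. Mihatsch, Sankaran, and Yang \cite[Conjecture 1.2]{MSY2} conjectured that transfer is already defined at this algebraic level. Writing $\cL_\aleph=\cO(\cP_\aleph)\subset C^\infty(\B)$, we can state our first main result.

\begin{thm}\label{thm:1}
For every $n\ge1$ one has
\[
\cL_\lin=\cL_0\oplus\dots\oplus\cL_n .
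\]
That is, every $f\in\cP_\lin$ has a transfer $(f_p)$ with $f_p\in\cP_p$, and every such family $(f_p)$ has a transfer in $\cP_\lin$.
\end{thm}

Let $\D$ be the algebra of $\G$-invariant differential operators on $\W$ with polynomial coefficients. Each $D\in\D$ has a \emph{radial part} $\rad D$, which is the operator on $\C^{2n}$ with $D(P\circ\pi)=((\rad D)P)\circ\pi$ for all polynomials $P$. The algebra $\cR=\rad\D$ acts on the spaces $\cL_\aleph$. Our second main result describes this action.

\begin{thm}\label{thm:2}
Each $\cL_p$ is a simple $\cR$-module. In particular, if $\gamma_p$ is the orbital integral of the Gaussian on $W_p$, then $\cL_\lin=\cR\gamma_0\oplus\dots\oplus\cR\gamma_n$.
\end{thm}

\begin{rem*}
\begin{enumerate}
\item Neither statement depends on the Haar measures or on multiplying $\omega$ by a nonzero constant on each chamber. By rescaling, $|x|^2/2$ may be replaced on all real forms simultaneously by $\alpha\tr(AA^*)+\beta(v^*v+uu^*)$ with $\alpha,\beta>0$.
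\item For the action of $\GL_n(\R)$ on $\mathfrak{gl}_{n+1}(\R)=W_\lin\times\R$ and its unitary counterparts, the same statements follow by tensoring with $\C[t]e^{-t^2/2}$.
\item The proof gives no bound for the degree of a transfer.
\end{enumerate}
\end{rem*}

\textbf{Methods.} In rank one we use the \emph{destratification} introduced by K\"uster and Ramacher \cite{KR} for Witten integrals of circle actions. They linearize a quadratic momentum map by Whitney's theorem on even functions, take the Fourier transform on the Lie algebra, and split the integral at the singular value. This separates the contribution of the top stratum from those of the lower strata, and no desingularization is needed.

For $n=1$, the integrals \eqref{eq:orb} are fiber integrals of the quadratic forms $\pm|z|^2$ and $uv$, to which their linearization and splitting apply. They yield the exact shape of the orbital integrals, and a boundary condition at the singular value which makes transfer compatible with the Fourier transform. For general $n$, we divide by $e^{\tr A^2/2}$ and take the Fourier transform in $A$. This turns a function of polynomial type into a distribution supported on Hermitian matrices. On the top stratum of its support the problem becomes a product of $n$ problems of rank one, so that transfer holds up to contributions of the lower strata. We do not compute these. We show instead that they form an $\cR$-module of dimension less than $2n$, and that no nonzero $\cR$-module is so small.

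\medskip
\textbf{Previous results.} Over $p$-adic fields the existence of transfer is due to W.~Zhang \cite{Zh}. Over $\R$, Xue \cite[Theorem 3.3]{Xu} proved that the Schwartz functions admitting a transfer are dense on both sides. Since $\cP_\aleph$ is dense in $\cS(W_\aleph)$, Theorem \ref{thm:1} contains the Lie algebra version of this statement. Mihatsch, Sankaran, and Yang constructed Gaussian test functions, which are transfers from the definite unitary form, with the Kudla--Millson formalism \cite{MSY1}. In \cite{MSY2} they formulated the conjecture above and studied the case of $\GL(2)$.

The compatibility of transfer with the Fourier transform (Proposition \ref{prop:F}) is not new. It is due to Zhang and, over $\R$, to Xue. We include a proof, which follows Zhang's induction and is phrased in terms of the Weil representation as in \cite{BP}. The algebra $\cR$ is a quotient of a quantized Gieseker variety. Proposition \ref{prop:B} is suggested by Losev's work on these algebras \cite{Lo1} and on generalized Bernstein inequalities \cite{Lo2}. Our proof of it is direct and ends with Joseph's argument for the Weyl algebra, see \cite[Chapter 9]{Co}. The use of invariant differential operators to exclude contributions of a singular set goes back to Harish-Chandra, compare \cite{LS}.

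\medskip
\textbf{Structure of the paper.} Section \ref{sec:2} collects basic facts on orbital integrals. Section \ref{sec:3} treats rank one and the Fourier transform. The top stratum is studied in Section \ref{sec:4} and the lower strata in Section \ref{sec:5}. The main results are proved in Section \ref{sec:6}.

\section{Background and setup}\label{sec:2}

\subsection{Orbits and orbital integrals}
Let $\kappa(x)$ be the matrix with columns $A^iv$ and $\kappa'(x)$ the matrix with rows $uA^i$, $0\le i<n$. Then $H=\kappa'\kappa$ and $\kappa(gx)=g\kappa(x)$. If $\Delta(x)\neq0$, then $A$ is a companion matrix in the basis $\kappa(x)$. Therefore $(\kappa,\pi)$ is an isomorphism
\begin{equation}\label{eq:triv}
\{x\in\W:\Delta\ne0\}\ \simeq\ \G\times\{b\in\C^{2n}:\Delta\neq0\}.
\end{equation}
The components of $\pi$ freely generate $\C[\W]^{\G}$. On $W_p$, the matrix $H(x)$ is the Gram matrix of the Hermitian form in the basis $\kappa(x)$, and the companion matrix of $b$ is self-adjoint for $H(b)$. Hence the set $W^{\rm rs}=\{x\in W:\Delta\neq0\}$ is a principal $G$-bundle over $\B$ in the linear case and over $\B_p$ in the unitary cases. In particular, every test function on the base is of the form $\cO h$ with $h\in C_c^\infty(W^{\rm rs})$.

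We write $\langle x\rangle=1+|x|$ and $\|g\|=\max(|g|,|g^{-1}|)$. Since each $W$ is a real form of $\W$, the algebra $\D$ acts on $\cS(W)$.

\begin{lem}\label{lem:orb}
Let $f\in\cS(W)$.
\begin{enumerate}
\item There is an $N_0$, independent of $f$, such that $\int_G|f(gx)|\,dg\le C_f\langle x\rangle^{N_0}|\Delta(x)|^{-N_0}$, where $C_f$ is a Schwartz seminorm of $f$.
\item On $W^{\rm rs}$ one has $dx=c\,|J(b)|\,dg\,db$, where $c>0$ and the nowhere vanishing function $J$ is the same for all real forms.
\item The function $\cO f$ is smooth, and for $D\in\D$, $\xi\in\fg=\mathrm{Lie}(G)$ and $g\in G$ one has
\[
\cO(Df)=(\rad D)\cO f,\qquad \cO(\xi f)=0,\qquad \cO(f\circ g)=\eta(g)\cO f.
\]
\end{enumerate}
\end{lem}
\begin{proof}
From $g=\kappa(gx)\kappa(x)^{-1}$ and $\kappa^{-1}=H^{-1}\kappa'$ we get $\|g\|\le C\langle x\rangle^N\langle gx\rangle^N|\Delta(x)|^{-1}$. Some negative power of $\|g\|$ is integrable, and (1) follows. For (2), let $J$ be the ratio of the algebraic volume forms $dx$ and $dg\wedge db$ in \eqref{eq:triv}. It is $\G$-invariant.

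In a local trivialization of $W^{\rm rs}$, all derivatives of $f$ decrease rapidly in $g$ by the same estimate. There $D=\rad D+\sum\xi_jD_j$ with left invariant vector fields $\xi_j$ on $G$. As $G$ is unimodular and $\omega$ is locally constant, this gives the first formula in (3). The other two follow from the invariance of $dg$.
\end{proof}

\subsection{Cartan decompositions}
Put $K=G\cap\mathrm U(n)$ and write $\fg=\fk\oplus\fp$, with $\fp$ consisting of Hermitian matrices. For $x\in W$ we set $A^\pm=(A\pm A^*)/2$, and denote by $\fa^\pm$ the spaces of these matrices. In the linear case $\fa^+$ and $\fa^-$ consist of symmetric and skew-symmetric matrices. In the unitary cases they consist of block diagonal and off-diagonal matrices. Always
\[
q:=\tr A^2=|A^+|^2-|A^-|^2,\qquad [\fp,\fa^\pm]\subset\fa^\mp .
\]
When passing from $W$ to $\W$, we extend the real linear maps $x\mapsto A^*,v^*,u^*$ complex linearly. They become $A^t,v^t,u^t$ in the linear case and $I_pAI_p,uI_p,I_pv$ in the unitary cases. Finally, let $B$ be the matrix with entries $B_{ij}=\partial/\partial A_{ji}$, and put
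\[
\Box_1=\tr B^2,\qquad \Box_2=\sum_i\partial_{v_i}\partial_{u_i}.
\]
On each real form these operators have real constant coefficients, so that $e^{it\Box_j}$ acts on $\cS(W)$ for $t\in\R$.

\section{Destratification in rank one and the Fourier transform}\label{sec:3}

\subsection{Fiber integrals of quadratic forms}
Fix $\epsilon=\pm1$. For $F\in\cS(\R^2)$ and $F'\in\cS(\C)$ put
\[
\phi_F(y)=\int_{\R^\times}F(t,y/t)\frac{dt}t\quad(y\neq0),\qquad
\phi^\epsilon_{F'}(y)=\int_0^{2\pi}F'(\sqrt{\epsilon y}\,e^{i\theta})\,d\theta\quad(\epsilon y>0).
\]
Up to constants, these are the densities of the pushforwards of $F\sgn(v)\,dv\,du$ along $y=uv$ and of $F'dz\,d\bar z$ along $y=\epsilon|z|^2$.

\begin{lem}\label{lem:one}
\begin{enumerate}
\item On the half-line $\epsilon y>0$, both functions are smooth up to $y=0$ and rapidly decreasing with all derivatives.
\item The functions $\phi_F$ with $F\in\C[v,u]e^{-(v^2+u^2)/2}$ are exactly those which agree on each half-line with an element of $\C[y]e^{-|y|}$. The functions $\phi^\epsilon_{F'}$ with $F'\in\C[z,\bar z]e^{-|z|^2}$ are exactly the elements of $\C[y]e^{-|y|}$.
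\item If $\phi_F=\phi^\epsilon_{F'}$ for $\epsilon y>0$, the same holds for $F_t=e^{it\partial_v\partial_u}F$ and $F'_t=e^{it\epsilon\partial_z\partial_{\bar z}}F'$.
\item Let $F\in\cS(\C^2)$ and $\Box=\partial_v\partial_u+\partial_{\bar v}\partial_{\bar u}$. If $\int_{\C^\times}F(t,y/t)\,d^\times t=0$ for all $y\in \C^\times$, the same holds for $e^{is\Box}F$, $s\in\R$.
\end{enumerate}
\end{lem}
\begin{proof}
We proceed as in \cite[Section 3]{KR}. By Whitney's theorem \cite{Wh}, a smooth function that is even in a variable is a smooth function of the square of that variable. Put $v=r+s$ and $u=r-s$, so that $uv=r^2-s^2$. Only the odd part of $F$ contributes to $\phi_F$. Separating parities in $r$ and $s$, we write it as
\[
rS_+(r^2,s^2)+sS_-(r^2,s^2)
\]
with smooth $S_\pm$. The derivatives of $S_\pm$ on the closed quadrant are obtained by applying $(2r)^{-1}\partial_r$ and $(2s)^{-1}\partial_s$. These operators preserve Schwartz functions that are even in both variables, so all derivatives decrease rapidly. On the hyperbola one has $dt/t=ds/r=dr/s$. Splitting at the singular value $y=0$, we obtain
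\begin{equation}\label{eq:split}
\phi_F(y)=2\int_\R S_+(y+s^2,s^2)\,ds\quad(y>0),\qquad
\phi_F(y)=2\int_\R S_-(r^2,r^2-y)\,dr\quad(y<0).
\end{equation}
This proves (1) for $\phi_F$. For $\phi^\epsilon_{F'}$ apply Whitney's theorem to the circular mean.

If $F$ is of polynomial type, $S_\pm(T,U)$ are polynomials times $e^{-T-U}$, so \eqref{eq:split} has the form stated in (2). The functions $r(uv)^ke^{-r^2-s^2}$ and $s(uv)^ke^{-r^2-s^2}$ give nonzero multiples of $y^ke^{-|y|}$ on one half-line and zero on the other. The claim for $F'$ is clear.

For (3), note that $\phi_{v\partial_vF}=\phi_{u\partial_uF}=y\phi_F'$. It follows that $\phi_{\partial_v\partial_uF}=(y\phi_F')'$, and the same formula holds for $\epsilon\partial_z\partial_{\bar z}$. Thus $\psi_t=\phi_{F_t}-\phi^\epsilon_{F'_t}$ solves $\partial_t\psi=i(y\psi')'$ on the half-line. By (1) and the closed graph theorem it is a differentiable curve in $L^2$. Again by (1), the boundary term $y\psi'\bar\psi$ vanishes at $0$ and at infinity. Hence $\|\psi_t\|_{L^2}$ is constant, and $\psi_t=0$.

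In (4), the hypothesis says that the pushforward of $F$ along $uv$ vanishes, or equivalently that $I_F(\zeta)=\int e^{2i\,\mathrm{Re}(\zeta uv)}F$ vanishes for all $\zeta\in\C$. For $\zeta\notin\R$ the function $|1+s\zeta|^{-2}e^{2i\,\mathrm{Re}(\zeta uv/(1+s\zeta))}$ is annihilated by $\partial_s-i\Box$. Therefore $I_{e^{is\Box}F}(\zeta)=|1+s\zeta|^{-2}I_F(\zeta/(1+s\zeta))=0$. By continuity this holds for all $\zeta$.
\end{proof}

\subsection{The Fourier transform on the Lie algebra}
Let $\F f(A,v,u)=\int e^{i\tr(AA')}f(A',v,u)\,dA'$, the integral being over the matrix part of $W$.

\begin{prop}\label{prop:F}
Let $f\in\cS(W_\lin)$ and $f'\in\cS(W_p)$ satisfy $\cO f=\cO f'$ on $\B_p$. Then the same holds for $e^{it\Box_j}f$ and $e^{it\Box_j}f'$, $j=1,2$. Moreover, $\cO\F f=c_p\,\cO\F f'$ on $\B_p$, with a constant $c_p\neq0$ independent of $f$ and $f'$.
\end{prop}
\begin{proof}
On each real form $\F$ is a nonzero multiple of $e^{iq/2}e^{-i\Box_1/2}e^{iq/2}$, so the last claim follows from the first. The first claim does not depend on the Haar measures, since we may rescale $f'$.

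We shall integrate in stages. Write $W=W'\oplus W''$, where the summands are the matrix and the vector part in either order. Let $w\in W'$ have a closed orbit with reductive stabilizer $G_w$. Choose a semialgebraic section $\sigma$ of $G\to Gw$ with $\|\sigma(z)\|$ minimal. This norm is semialgebraic and locally bounded on a closed set, so it grows polynomially in $z$. The invariant measure $dz$ on $Gw$ also has polynomial growth. Hence
\[
f^\flat(w'')=\int_{Gw}\eta(\sigma(z))\,f(z,\sigma(z)w'')\,dz
\]
converges in $\cS(W'')$. The orbital integrals of $f$ at the points $(w,w'')$ are those of $f^\flat$ under $G_w$. The map $f\mapsto f^\flat$ commutes with $e^{it\Box_j}$ if $\Box_j$ acts on $W''$.

\emph{The operator $\Box_2$.} By continuity it suffices to treat points $b\in\B_p$ whose characteristic polynomial has simple roots. Fix matrices with this polynomial on both sides, coming from points over $b$, and take them for $w$. The vector parts decompose into eigenspaces.
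\begin{itemize}
\item A real root contributes $\R^2$ with the group $\R^\times$ and the invariant $y_j=u_jv_j$ on the linear side. On the unitary side it contributes $\C$ with the group $\mathrm U(1)$ and $y_j=\epsilon_j|z_j|^2$.
\item A pair of conjugate roots contributes $\C^2$ on both sides, with $t\in\C^\times$ acting by $(tv_j,t^{-1}u_j)$ and $y_j=u_jv_j$.
\end{itemize}
The $y_j$ parametrize the points of the base over the given polynomial. Up to a fixed sign, $\omega$ is the product of the $\sgn v_j$ over the real roots, and $\Box_2$ is the sum of the operators in Lemma \ref{lem:one}(3),(4). By hypothesis, the orbital integrals of $f^\flat$ and $f'^\flat$ agree wherever all $y_j\neq 0$ and $\epsilon_jy_j>0$ for the real roots. Fix all but one of the $y_j$, integrate over the corresponding factors of the torus, and apply Lemma \ref{lem:one} to the remaining factor. Doing so for one factor after the other proves the claim.

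\emph{The operator $\Box_1$.} We use induction on $n$, the case $n=0$ being empty. By continuity we may assume $c=uv\neq0$, and we take the vector part for $w$. Choose bases whose last vector is $v$ and whose other vectors span $\ker u$, and write
\begin{equation}\label{eq:block}
A=\begin{pmatrix}A_1&v_1\\u_1&d\end{pmatrix},\qquad x_1=(A_1,v_1,u_1).
\end{equation}
On the linear side $x_1$ runs through the linear form of rank $n-1$. On the unitary side it runs through the unitary form attached to $v^\perp$ with the Hermitian form divided by $c$. The stabilizers of $w$ are the corresponding groups. On both sides $\pi(x)$ is the same function of $(c,d,\pi(x_1))$. Moreover $\Delta(x)=c^n\Delta(x_1)$, and $\omega(x)=\pm\omega(x_1)$ with a fixed sign. So for each $d$ the functions $f^\flat(\cdot,d)$ and $f'^\flat(\cdot,d)$ satisfy the hypothesis in rank $n-1$, up to a fixed constant. Now $\Box_1=\Box_1'+2\Box_2'+\partial_d^2$, where the primes refer to $x_1$. The induction hypothesis applies to the first two terms, and $e^{it\partial_d^2}$ commutes with orbital integrals in $x_1$.
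\end{proof}

\section{Contribution of the top stratum}\label{sec:4}

Let $\disc A$ be the discriminant of the characteristic polynomial, and put
\[
\fd=\Delta\cdot\disc A,\qquad \T=e^{q/2}\F,\qquad \fD=\T\,\fd\,\T^{-1}=\fd\big(i(A-B),v,u\big)\in\D .
\]
The operator $\fD$ is the same for all real forms. This section proves that transfer holds up to $\fD$-torsion.

\begin{prop}\label{prop:top}
Put $\cL'=\cL_0\oplus\dots\oplus\cL_n$. For every $\phi\in\cL_\lin$ there is an $N$ with $(\rad\fD)^N\phi\in\cL'$. For every $\phi\in\cL'$ there is an $N$ with $(\rad\fD)^N\phi\in\cL_\lin$.
\end{prop}

Fix a real form. Since $e^{-q/2}e^{-|A|^2/2}=e^{-|A^+|^2}$, the space of distributions $\N=\T^{-1}\cP$ is
\[
\N=\C[A^+,v,u]\,e^{-|A^+|^2/4-(v^*v+uu^*)/2}\otimes\C[\partial_{A^-}]\,\delta_0(A^-).
\]
The bijection $\T:\N\to\cP$ commutes with $\fg$. Let $\N_j$ consist of the elements involving at most $j$ derivatives of $\delta_0$. The elements of $\N_0$ are finite measures that give no mass to $\{\fd=0\}$.

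\begin{lem}\label{lem:red}
For each $\Theta\in\N$ there is an $N$ with $\fd^N\Theta\in\N_0+\fg\N$.
\end{lem}
\begin{proof}
One has $\N_j/\N_{j-1}\simeq\C[A^+,v,u]\otimes S^j(\fa^-)$, and a polynomial acts on this quotient by its restriction to $A^-=0$. An element $\xi\in\fp$ maps $\N_{j-1}$ to $\N_j$ and induces, up to sign, multiplication by $[\xi,A^+]\in\fa^-$. The map $\fp_\C\to\fa^-_\C$, $\xi\mapsto[\xi,A^+]$, is onto whenever $\disc A^+\ne0$, as one sees by diagonalizing $A^+$. By the Nullstellensatz, the cokernel of $\C[A^+]\otimes\fp\to\C[A^+]\otimes\fa^-$ is killed by a power of $\disc A^+$. Thus $\fd^M\N_j\subset\N_{j-1}+\fg\N$ for some $M$ and all $j\ge1$. Since $\fd$ commutes with $\fg$, the claim follows by induction on $j$.
\end{proof}

Let $\mathcal E_p$ be the space of measures on $\B_p$ obtained by pushing forward the measures
\[
P(\lambda,y)\,e^{-|\lambda|^2/4-\sum|y_i|}\,d\lambda\,dy\quad\text{on}\quad\{(\lambda,y)\in\R^n\times\R^n:\ y_1,\dots,y_p>0>y_{p+1},\dots,y_n\},
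\]
with $P$ a polynomial, along the map with components $\sum_i\lambda_i^k$, $1\le k\le n$, and $\sum_i\lambda_i^ky_i$, $0\le k<n$. Put $\mathcal E_\lin=\bigoplus_p\mathcal E_p$.

\begin{lem}\label{lem:E}
For the real form $W_\aleph$ one has $\pi_*(\omega\N_0)\subset\mathcal E_\aleph$. Conversely, for each $\nu\in\mathcal E_\aleph$ one has $\fd^N\nu\in\pi_*(\omega\N_0)$ for large $N$.
\end{lem}
\begin{proof}
Let $\Theta\in\N_0$ have the polynomial factor $P(A^+,v,u)$. Averaging over $K$, we may assume that $P$ transforms under $K$ by $\eta$. For $A=\diag(\lambda)$, the point $\pi(x)$ is the image of $(\lambda,y)$ with $y_i=u_iv_i$. By Weyl's integration formula on $\fa^+$, the measure $\pi_*(\omega\Theta)$ is a fixed nonzero multiple of the pushforward of
\begin{equation}\label{eq:weyl}
P(\diag\lambda,v,u)\,j(\lambda)\,\varsigma(v)\,e^{-|\lambda|^2/4-(v^*v+uu^*)/2}\,d\lambda\,d(v,u).
\end{equation}
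In the unitary cases $\varsigma=1$, and $j$ is the product of the squared Vandermonde determinants of the two blocks. In the linear case the Jacobian $\prod_{i<k}|\lambda_k-\lambda_i|$ combines with $\omega$ to give $j=\prod_{i<k}(\lambda_k-\lambda_i)$ and $\varsigma=\prod_i\sgn v_i$.

Apply Lemma \ref{lem:one}(2) to each pair $(v_i,u_i)$ and permute the indices. This shows that if $Pj$ is replaced in \eqref{eq:weyl} by an arbitrary polynomial $Q(\lambda,v,u)$, the resulting pushforwards form exactly $\mathcal E_\aleph$. The first claim follows.

Conversely, let $Q$ be given. Let $K'$ be the normalizer of the diagonal matrices in $K$. The polynomial $j$ divides $\disc$, and $j\varsigma$ transforms under $K'$ by $\eta$. Let $P_1$ be the $\eta$-twisted $K'$-average of $Q\disc/j$. The natural map from $K_\C\times_{K'_\C}\{\lambda\in \C^n:\disc\neq0\}$ to $\{A^+\in\fa^+_\C:\disc\ne0\}$ is an isomorphism. Hence $\disc^MP_1$ extends to an equivariant polynomial $P$ for some $M$. For this $P$, the pushforward of \eqref{eq:weyl} is $\disc^{M+1}$ times the measure defined by $Q$. It remains to multiply by $\Delta^{M+1}$.
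\end{proof}

\begin{lem}\label{lem:pars}
Let $\Theta$ on $W_\lin$ and $\Theta_p$ on $W_p$, $0\le p\le n$, lie in the respective spaces $\Delta^{N_0}\N_0$. If $\pi_*(\omega\Theta)=\sum_p\pi_*\Theta_p$, then $\cO\T\Theta=\sum_pc'_p\,\cO\T\Theta_p$, with nonzero constants $c_p'$.
\end{lem}
\begin{proof}
On any real form, for $\Theta\in\Delta^{N_0}\N_0$ and $h\in C_c^\infty(W^{\rm rs})$, we claim that
\begin{equation}\label{eq:pars}
\begin{split}
c\int_\B\cO(\F\Theta)\,\cO h\,|J|\,db&=\int_G\eta(g)\int_W\F\Theta(x)\,h(gx)\,dx\,dg\\
&=\int_G\eta(g)\int_W\F h(gx)\,d\Theta(x)\,dg=\int_\B\cO(\F h)\,d\pi_*(\omega\Theta).
\end{split}
\end{equation}
The first step is Lemma \ref{lem:orb}(2). The integrals in it converge absolutely, because $\F\Theta=e^{-q/2}\T\Theta$ is a Schwartz function times an invariant function, and $\cO h$ has compact support. The second step is Parseval's formula. The third is Fubini's theorem, which applies by Lemma \ref{lem:orb}(1).

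Now let $\psi\in C_c^\infty(\B_p)$, and choose $h$ on $W_\lin$ and $h'$ on $W_p$ with $\cO h=\cO h'=\psi$. By Proposition \ref{prop:F}, $\cO\F h$ equals $c_p\cO\F h'$ on $\B_p$. It vanishes on the other chambers, by the same proposition applied with the zero function on the unitary side. Comparing \eqref{eq:pars} for $(\Theta,h)$ and $(\Theta_p,h')$ gives $\cO\F\Theta=c_p'\cO\F\Theta_p$ on $\B_p$. Multiplying by $e^{q/2}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:top}]
Write $\phi\in\cL_\lin$ as $\cO\T\Theta$ with $\Theta\in\N$. Then $(\rad\fD)^N\phi=\cO\T(\fd^N\Theta)$, so we are free to multiply $\Theta$ by powers of $\fd$. By Lemmas \ref{lem:red} and \ref{lem:orb}(3) we may assume $\Theta\in\N_0$. By Lemma \ref{lem:E}, after a further multiplication, $\pi_*(\omega\Theta)=\sum_p\pi_*\Theta_p$ with $\Theta_p\in\N_0$ on $W_p$. Multiply all these measures by $\fd^{N_0}$ and apply Lemma \ref{lem:pars}. For the converse, start from $\phi\in\cL_p$ and argue in the same way, with $\Theta_{p'}=0$ for $p'\ne p$.
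\end{proof}

\section{Contributions of the lower strata}\label{sec:5}

Filter $\D$ by the total degree in coordinates and derivatives, and let $F_d\subset\cR$ be the image of the $d$-th step. The graded algebra $\mathcal C=\gr\D$ is the finitely generated algebra of invariant polynomials in the matrices $A,B$, the columns $v,\partial_u$ and the rows $u,\partial_v$. By the first fundamental theorem \cite{Pr} it is generated by
\begin{equation}\label{eq:fft}
\tr w,\qquad uwv,\qquad uw\partial_u,\qquad \partial_vwv,\qquad \partial_vw\partial_u,
\end{equation}
where $w$ runs through the words in $A$ and $B$.

The \emph{dimension} of a finitely generated $\cR$-module $\mathcal M$ is the dimension of the support of the $\mathcal C$-module $\gr\mathcal M$ for a good filtration. This support does not depend on the filtration. If the dimension is $k$, then $\dim F_dm=O(d^k)$ for each $m\in\mathcal M$.

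\subsection{An upper bound for the dimension}
Fix a real form, filter $\cP$ by the degree of the polynomial factor, and give $\cL=\cO(\cP)$ the quotient filtration. On $\gr\cP=\C[\W]$, an element of $\mathcal C$ acts by its value at
\begin{equation}\label{eq:lag}
B=-A^*,\qquad \partial_v=-v^*,\qquad \partial_u=-u^*.
\end{equation}
In particular, the symbol $\bar\fD$ of $\fD$ acts by a nonzero multiple of $\fd(A^+,v,u)$. An element $\xi\in\fp$ raises the degree by two, with symbol $\pm\tr(\xi\mu)$, where
\[
\mu=-2[A^+,A^-]+vv^*-u^*u\ \in\ \fp_\C .
\]
By Lemma \ref{lem:orb}(3), the $\mathcal C$-module $\gr\cL$ is therefore a quotient of the $(K,\eta)$-isotypic part $E$ of $\C[\W]/(\mu)$.

\begin{prop}\label{prop:dim}
The $\mathcal C$-module $E$ is finitely generated, so that the filtration of $\cL$ is good. Its support has dimension at most $2n$, and that of $E/\bar\fD E$ has dimension at most $2n-1$. In the unitary cases the support of $E$ has only one component of dimension $2n$, and $E$ has length one at its generic point.
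\end{prop}
\begin{proof}
The module $E$ is finite over $\C[\W]^K$. In the linear case this algebra is generated by the values of \eqref{eq:fft} at \eqref{eq:lag}, by the first fundamental theorem for $\mathrm O(n)$ \cite{Pr}. In the unitary cases one needs in addition the functions $\tr(I_pw)$, with $w$ a word in $A$ and $A^*$ \cite{LP}. These are integral over the others, because $(I_pw)^2$ is again a word. So $E$ is finite over $\mathcal C$.

Let $Y=\{\mu=0\}\subset\W$. Each component of $Y$ has dimension at least $\dim\W-\dim\fp=\dim\fk+2n$. We claim that
\begin{equation}\label{eq:bad}
\dim\,Y\cap\{\disc A^+=0\}<\dim\fk+2n .
\end{equation}
Fix $S\in\fa^+_\C$, and indicate centralizers of $S$ in the complexified spaces by a subscript. For $A^+=S$, the equation $\mu=0$ can be solved for $A^-$ if and only if
\begin{equation}\label{eq:solv}
v^*\xi v=u\xi u^*\qquad\text{for all }\xi\in\fp_S ,
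\end{equation}
and the solutions then form an affine space over $\fa^-_S$. Let $c$ be the codimension of the set \eqref{eq:solv} in $\C^{2n}$. The part of $Y$ lying over the $K_\C$-orbit of $S$ has dimension
\[
\dim\fk+2n-\varepsilon,\qquad \varepsilon=\dim\fk_S-\dim\fa^-_S+c .
\]
The number $\varepsilon$ is a sum of contributions from the generalized eigenspaces of $S$. We check that an eigenspace of dimension $m$ contributes at least $1$, and at least $2$ if $m\geq2$.

In the linear case $\fa^-=\fk$, and \eqref{eq:solv} reads $(v^t+u)\xi(v-u^t)=0$. For $\xi=1$ this is a quadric of rank $2m$, so $c\geq1$. If $m\geq2$, this quadric is irreducible, and $\fp_S$ contains a non-scalar element: $S$ itself or, if $S$ is scalar, any non-scalar symmetric matrix. Hence $c\ge2$.

In the unitary cases $\fa^-_\C=\fp_\C$. Let $\alpha$ and $\beta$ be the transposes of the Jordan partitions of $S$ on the two blocks of the eigenspace. Then
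\[
\dim\fk_S-\dim\fp_S=\sum_j(\alpha_j-\beta_j)^2 .
\]
If one block is zero, this is at least $m$. Otherwise there are nonzero maps commuting with $S$ in both directions between the blocks. They give two nontrivial equations \eqref{eq:solv} in disjoint sets of variables, so $c\ge2$.

Consequently $\varepsilon\ge r+1$ if $S$ has $r<n$ distinct eigenvalues. The characteristic polynomials with $r$ distinct roots form a variety of dimension $r$, and each of them belongs to finitely many $K_\C$-orbits in $\fa^+_\C$. This proves \eqref{eq:bad}. Thus the set $\{\disc A^+\neq0\}$ is dense in $Y$.

On this set we may conjugate $A^+$ to $\diag(\lambda)$. Then $A^-$ is determined by $(\lambda,v,u)$, and $\Delta(A^+,v,u)=\disc A^+\prod_i u_iv_i$. In the linear case the remaining equations are $v_i^2=u_i^2$. In the unitary cases there are none, and the $K$-invariants depend only on $\lambda$ and $y_i=u_iv_i$. In both cases $Y/\!/K_\C$ has dimension at most $2n$, and $\bar\fD$ vanishes identically on none of its components. This gives the two dimension bounds.

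In the unitary cases the equation $\mu=0$ can be solved linearly for $A^-$ where $\disc A^+\neq0$. So $E[\bar\fD^{-1}]$ is the domain $\C[\lambda,y][\fd^{-1}]^{S_p\times S_{n-p}}$. The image of $\mathcal C$ contains $\tr (A^+)^k$, $u(A^+)^kv$ and $u(A^+)^kI_pv$ for all $k$. Where $\fd\ne0$, these functions determine the unordered set of triples $(\lambda_i,y_i,(I_p)_{ii}y_i)$, and hence $(\lambda,y)$ up to $S_p\times S_{n-p}$. Therefore they generate the field of fractions, which proves the last claim.
\end{proof}

\subsection{A lower bound for the dimension}
For $a,b\in\cR$ we write $a\prec_db$ if $a$ lies in the linear span of $F_d\,b\,F_d$. If $a\prec_db\prec_{d'}c$, then $a\prec_{d+d'}c$. From now on we omit the symbol $\rad$. The operators
\[
e=uv,\qquad f=-\Box_2,\qquad h=\sum_i(v_i\partial_{v_i}+u_i\partial_{u_i})+n
\]
form an $\mathfrak{sl}_2$-triple. Let $\cR^{(j)}$ be the eigenspace of $\ad h$ with eigenvalue $j$.

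\begin{lem}\label{lem:e}
There is a $C$ such that $e^{N-1}\prec_Ce^N$ for all $N\geq1$.
\end{lem}
\begin{proof}
Consider the following elements of $\cR^{(0)}$:
\[
s_k=\tr A^k,\qquad Z=\sum_{a,b}\partial_{v_a}B_{ab}v_b,\qquad
\vartheta_k=\sum_a\partial_{u_a}(uA^k)_a=\sum_a\partial_{v_a}(A^kv)_a .
\]
The two expressions for $\vartheta_k$ have the same radial part, because their difference is the vector field generated by $A^k\in\mathfrak{gl}_n$, which is tangent to the orbits. In particular $2\vartheta_0=h+n$. Using the second expression in the first formula below, and the first expression in the second, one finds
\[
[Z,s_k]=k\vartheta_{k-1},\qquad [Z,\vartheta_k]=\sum_{i+j=k-1}(\partial_vA^j\partial_u)(uA^iv).
\]
So $(\ad Z)^2s_k$ lies in the two-sided ideal $\mathcal I=\cR^{(-2)}\cR^{(2)}$ of $\cR^{(0)}$. The $(n+1)$-st elementary symmetric function of the eigenvalues of $A$ vanishes. By Newton's identities, $s_1^{n+1}$ is therefore a linear combination of products of at most $n$ of the $s_k$. Apply $(\ad Z)^{n+1}$ to this relation. By the Leibniz rule we get $\vartheta_0^{n+1}\in\mathcal I$.

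Every monomial of weight $2$ in the generators \eqref{eq:fft} contains a factor $uwv$. By induction on the degree, $\cR^{(2)}$ lies in the left ideal generated by the operators $uwv$. Hence
\[
(h+n)^{n+1}=\sum_ia_i\,(uw_iv)
\]
for finitely many $a_i\in\cR$ and words $w_i$. The operator $uw_iv$ commutes with $e$ and equals $[\partial_vw_iv,e]$. It follows that
\[
N(h+n)^{n+1}e^{N-1}=\sum_ia_i\,[\partial_vw_iv,e^N],\qquad\text{while}\qquad N(h-N+1)e^{N-1}=[e^N,f].
\]
Finally, $(h+n)^{n+1}=(N-1+n)^{n+1}+Q_N(h)(h-N+1)$ with a polynomial $Q_N$ of degree $n$, and $N-1+n\neq0$. This expresses $e^{N-1}$ through $e^N$ with factors of bounded degree.
\end{proof}

\begin{lem}\label{lem:Delta}
There is a $C$ such that $1\prec_{Ck}\Delta^k$ for all $k\ge1$.
\end{lem}
\begin{proof}
We use induction on $n$. For $n=0$ one has $\Delta=1$. The set $\{e\neq0\}\subset\W$ is $\G\times_{\GL_{n-1}(\C)}\Sigma$, where $\Sigma$ consists of the triples $(A,v,cv^t)$ with $c\ne0$ and $v$ the last basis vector. In the notation \eqref{eq:block}, $\Sigma$ has coordinates $(x_1,d,c)$, and $\Delta=c^n\Delta(x_1)$ on it.

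An invariant operator $D$ in the variable $x_1$ extends to a $\G$-invariant algebraic operator $\tilde D$ on $\{e\neq0\}$ which acts along the translates of $\Sigma$ and commutes with $e$. The map $D\mapsto\tilde D$ is multiplicative, and $\tilde D$ kills invariant functions if $D$ does. A power of $e$ clears the poles of $\tilde D$. Since the graded algebra in rank $n-1$ is finitely generated, there is an $M$ such that $e^{Ml}\tilde D$ is an element of $\D$ of degree $O(l)$ whenever $D$ has degree at most $l$.

Extend the relation $1\prec_{Ck}\Delta(x_1)^k$ in this way and clear poles on both sides. We obtain $e^N\prec_{C'k}\Delta^k$ with $N\le C'k$. By Lemma \ref{lem:e}, $1\prec_{C''N}e^N$.
\end{proof}

\begin{prop}\label{prop:B}
Every nonzero finitely generated $\cR$-module has dimension at least $2n$.
\end{prop}
\begin{proof}
Let $\mathcal A\supset\cR$ be the Weyl algebra of $\C^{2n}$, with its filtration $\mathcal A_d$ by total degree. By \eqref{eq:triv}, each derivative $\partial_{b_j}$ lifts to an invariant vector field on $\{\Delta\neq0\}$. So $\Delta^M\partial_{b_j}\in\cR$ for some $M\ge1$. By induction on $d$,
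\[
\Delta^{Md}\mathcal A_d+\mathcal A_d\Delta^{Md}\subset F_{Cd}.
\]
Let $0\neq D\in\Delta^{Md}\mathcal A_d$. Then $D\in\mathcal A_{C_1d}$, and taking iterated commutators with the generators of $\mathcal A$ shows that $1\in\mathcal A_{C_1d}\,D\,\mathcal A_{C_1d}$. Multiply on both sides by $\Delta^{MC_1d}$ and apply Lemma \ref{lem:Delta}. This gives $1\prec_{C_2d}D$, with $C_2$ independent of $D$ and $d$.

If $m\neq0$ is an element of an $\cR$-module, $D$ can therefore not annihilate $F_{C_2d}\,m$. So the linear map
\[
\Delta^{Md}\mathcal A_d\longrightarrow\mathrm{Hom}\big(F_{C_2d}\,m,\ F_{(C+C_2)d}\,m\big)
\]
is injective. As $\dim\mathcal A_d$ is of order $d^{4n}$, we get $\dim F_{(C+C_2)d}\,m\ge c\,d^{2n}$ with $c>0$.
\end{proof}

\section{Proof of the main results}\label{sec:6}

\subsection{Proof of Theorem \ref{thm:1}}
By Lemma \ref{lem:orb}(3), the spaces $\cL_\lin$ and $\cL'=\bigoplus_p\cL_p$ are $\cR$-submodules of $C^\infty(\B)$. The sum is direct because the chambers are disjoint. Let $\mathcal Q$ be one of the modules
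\[
\cL_\lin/(\cL_\lin\cap\cL'),\qquad \cL_p/(\cL_p\cap\cL_\lin),\quad 0\le p\le n.
\]
By Proposition \ref{prop:dim}, $\mathcal Q$ is finitely generated, and its support lies in that of the corresponding module $E$. By Proposition \ref{prop:top}, a finite set of generators of $\mathcal Q$ is annihilated by some power $\fD^N$. For the good filtration defined by these generators, $\bar\fD^N$ annihilates $\gr\mathcal Q$, since $\mathcal C$ is commutative. Hence the support of $\mathcal Q$ lies in that of $E/\bar\fD E$, which has dimension at most $2n-1$. Proposition \ref{prop:B} now gives $\mathcal Q=0$. Thus $\cL_\lin\subset\cL'$ and $\cL_p\subset\cL_\lin$ for all $p$. \qed

\subsection{Proof of Theorem \ref{thm:2}}
The Gaussian is positive, so $\gamma_p\ne0$ and $\cL_p\neq0$. Let $\mathcal M\subset\cL_p$ be a nonzero submodule. The induced filtrations are good and give an exact sequence
\[
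0\longrightarrow\gr\mathcal M\longrightarrow\gr\cL_p\longrightarrow\gr(\cL_p/\mathcal M)\longrightarrow0 .
\]
The middle term is a quotient of $E$. By the last claim of Proposition \ref{prop:dim} and the additivity of length, at most one of the outer terms has dimension $2n$. By Proposition \ref{prop:B} the first one does. Hence $\cL_p/\mathcal M$ has dimension less than $2n$, and it vanishes by the same proposition. So $\cL_p$ is simple and equals $\cR\gamma_p$. The formula for $\cL_\lin$ follows from Theorem \ref{thm:1}. \qed

\section*{Index of Notation}

\noindent\begin{tabular}{lll}
$W_\lin$, $W_p$ & The linear and unitary real forms of $\W$ & Section 1\\
$\pi$, $\Delta$, $\B_p$ & Invariants, Hankel determinant, chambers & Section 1\\
$\cO$, $\omega$, $\eta$ & Orbital integral, transfer factor, character & Eq.\ \eqref{eq:orb}\\
$\cP_\aleph$, $\cL_\aleph$ & Functions of polynomial type, their orbital integrals & Section 1\\
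$\D$, $\cR$ & Invariant differential operators, their radial parts & Section 1\\
$A^\pm$, $B$, $q$ & Cartan components of $A$, matrix of derivatives, $\tr A^2$ & Section \ref{sec:2}\\
$\F$ & Fourier transform in $A$ & Section \ref{sec:3}\\
$\T$, $\fd$, $\fD$ & $e^{q/2}\F$, $\Delta\cdot\disc A$, $\T\fd\T^{-1}$ & Section \ref{sec:4}\\
$F_d$, $\mathcal C$ & Filtration of $\cR$, graded algebra of $\D$ & Section \ref{sec:5}
\end{tabular}

\begin{thebibliography}{99}
\bibitem{BP} R. Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. \textbf{170} (2021).
\bibitem{Co} S. C. Coutinho, \emph{A primer of algebraic $D$-modules}, Cambridge University Press, 1995.
\bibitem{JR} H. Jacquet and S. Rallis, \emph{On the Gross--Prasad conjecture for unitary groups}, in: On certain $L$-functions, Clay Math. Proc. \textbf{13}, 2011.
\bibitem{KR} B. K\"uster and P. Ramacher, \emph{Asymptotic expansion of generalized Witten integrals for Hamiltonian circle actions}, arXiv preprint, 2019.
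\bibitem{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. \textbf{317} (1990).
\bibitem{LS} T. Levasseur and J. T. Stafford, \emph{Invariant differential operators and an homomorphism of Harish-Chandra}, J. Amer. Math. Soc. \textbf{8} (1995).
\bibitem{Lo1} I. Losev, \emph{Etingof conjecture for quantized quiver varieties II: affine quivers}, arXiv:1405.4998.
\bibitem{Lo2} I. Losev, \emph{Bernstein inequality and holonomic modules}, Adv. Math. \textbf{308} (2017).
\bibitem{MSY1} A. Mihatsch, S. Sankaran, and T. Yang, \emph{Gaussian test functions and Jacquet--Rallis transfer}, arXiv:2508.12598.
\bibitem{MSY2} A. Mihatsch, S. Sankaran, and T. Yang, \emph{Jacquet--Rallis transfer for $\GL(2)$}, arXiv:2609.13119.
\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. \textbf{19} (1976).
\bibitem{Wh} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943).
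\bibitem{Xu} H. Xue, \emph{On the global Gan--Gross--Prasad conjecture for unitary groups: approximating smooth transfer of Jacquet--Rallis}, J. Reine Angew. Math. \textbf{756} (2019).
\bibitem{Zh} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. \textbf{180} (2014).
\end{thebibliography}

\end{document}
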